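# Reductive quotients, symplectic singularities, and representation spaces of surface group systems

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\pi$ be the fundamental group of a compact oriented surface of genus $\ell$ with $n$ boundary circles, and let $\mathbf C=(C_1,\dots,C_n)$ be conjugacy classes in a Lie group $G$. Guruprasad, Huebschmann, Jeffrey and Weinstein [8] obtained the space of representations of $\pi$ with boundary values in $\mathbf C$ by finite dimensional symplectic reduction. For compact $G$ they deduced that it is a stratified symplectic space. They left the noncompact case open, pointing to algebraic quotients as the likely setting. Their construction was later recast in terms of group valued moment maps [2].

Suppose that $G$ is a connected complex reductive group. The algebraic quotient $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$, formed with boundary values in the closures $\overline C_j$, is an affine variety, and one can ask for more than a stratification. Following Beauville [3], a normal variety has *symplectic singularities* if its smooth locus carries a symplectic form which extends to a regular 2-form on a resolution. Such singularities are rational and Gorenstein. We prove the following results, with no genericity assumption on the classes.

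- For every $G$, every genus and all classes, the normalization of $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$ has symplectic singularities (Theorem 3.1). The same holds for the reduction of any smooth affine quasi-Hamiltonian variety, and for any Hamiltonian reduction of an affine variety with symplectic singularities.
- In positive genus the quotient need not be normalized. If the $\overline C_j$ are normal, for instance if the classes are semisimple, the quotient scheme is reduced and normal, and has symplectic singularities. For arbitrary classes this holds once each $\overline C_j$ is replaced by its normalization (Theorem 7.1).
- In genus zero the preceding statement is false, already for $\mathrm{Sp}_4$ and four semisimple classes (Theorem 8.1).

Several cases were known. For closed surfaces, symplectic singularities were established by Bellamy and Schedler [4] in type A, and by Herbig, Schwarz and Seaton [9] and Shu [26] in general. The case of the closed torus rests on work of Li, Nadler and Yun [17]. Punctured surfaces with $G=\mathrm{GL}_N$ have been treated by means of multiplicative quiver varieties [24], [14]. For general $G$ the closest work is that of Su [28]. Under a genericity condition which excludes reducible representations, Su shows that in positive genus the quotient is normal if and only if all the $\overline C_j$ are. Thus our hypothesis on the closures cannot be dropped.

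For linear actions, Kaledin, Lehn and Sorger conjectured that the components of a symplectic reduction have symplectic singularities; see [29]. Theorem 3.1 proves this up to normalization. Earlier criteria, under hypotheses on the action, are in [9]; for hyperkähler quotients compare [21, §6.3].

The main point of the first result is that a reductive quotient map takes closed invariant sets to closed sets after any base change. Hence every divisor on a resolution of the quotient is visible upstairs, where the 2-form is regular. The descent of forms along quotients of smooth varieties was studied by Brion [7] and Jamet [12], and testing regularity on a surjective cover is the principle behind the $h$-differentials of Huber and Jörder [11]. The second result uses a dimension estimate which extends the isotropy of the nullcone [30, Prop. 5]. It reduces normality to strata of codimension at most two, where we show that the quotient is Cohen–Macaulay.

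We do not count the components of these spaces, and we do not treat real forms of $G$.

## 1. Representation spaces of surface group systems

We work over $\mathbb C$. Let $G$ be connected and reductive, and fix a nondegenerate invariant symmetric bilinear form on its Lie algebra $\mathfrak g$. Write
$$\pi=\langle x_1,y_1,\dots,x_\ell,y_\ell,z_1,\dots,z_n;\ r\rangle,\qquad r=\prod[x_i,y_i]\,z_1\cdots z_n .$$
Let $\widehat C_j$ be the normalization of $\overline C_j$, and put
$$\overline X=G^{2\ell}\times\prod\overline C_j,\qquad \widehat X=G^{2\ell}\times\prod\widehat C_j .$$
The relator defines equivariant maps $r$ from these varieties to $G$. Let $\overline Z$ and $\widehat Z$ be the scheme theoretic fibres over $e$, and put
$$\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}=(\overline Z/\!/G)_{\rm red},\qquad \operatorname{Rep}(\pi,G)_{\widehat{\mathbf C}}=\widehat Z/\!/G .$$
The second space is a priori only a scheme.

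The closure of a class $C$ is a finite union of classes, all of even dimension. It is a homogeneous bundle over $G/G_s$, where $s$ is the semisimple part of an element of $C$, and the fibre is a union of nilpotent orbit closures in $\mathfrak g_s$. By the theorem of Hinich [10] and Panyushev [22], $\widehat C$ therefore has rational Gorenstein, hence canonical, singularities.

Sections 2–4 apply to an affine $G$-variety $X$ of any of the following kinds. Each comes with a map $r$ and a finite partition into smooth irreducible $G$-stable *leaves* $L$, carrying invariant 2-forms $\omega_L$.

(a) $X=\overline X$. The leaves are the products $G^{2\ell}\times\prod C_j'$, for classes $C'_j\subseteq\overline C_j$, with their quasi-Hamiltonian forms. These induce the cup product pairing on parabolic cohomology studied in [8].

(b) $X$ is a smooth affine quasi-Hamiltonian $G$-variety with moment map $r$. The leaves are its components.

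(c) $X$ has symplectic singularities, and the action is Hamiltonian with equivariant moment map $r\colon X\to\mathfrak g^*\cong\mathfrak g$. The leaves are the symplectic leaves, and $e$ stands for $0$.

Put $Z=r^{-1}(e)$ and $Y=(Z/\!/G)_{\rm red}$, and write $q$ for quotient maps. In all three cases the following properties hold.

**(P1)** The normalization $\widehat L$ of the closure of $L$ has canonical singularities, and $\widehat L\setminus L$ has codimension at least two.

**(P2)** For $z\in L$, the image of $d_zr\colon T_zL\to\mathfrak g$ (after left translation) is $\mathfrak g_z^\perp$.

**(P3)** For $z\in L\cap Z$, the form $\omega_L$ is nondegenerate at $z$, and $\ker d_zr$ is the orthogonal of $\mathfrak gz$. The form $d\omega_L$ is a pull-back under $r$.

**(P4)** On $G\times L$, the pull-backs of $\omega_L$ under the action and under the projection differ by $(\mathrm{Id}\times r)^*\eta$, for a 2-form $\eta$ whose restriction to $G\times\{e\}$ is zero.

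**(P5)** For each $f\in\mathcal O(X)^G$ there is an invariant derivation $v_f$ of $\mathcal O(X)$ which is tangent to the leaves, annihilates $r$, and satisfies $\iota(v_f)\omega_L=df$ on each leaf.

For (a) and (b), properties (P2)–(P4) follow from the quasi-Hamiltonian axioms [2, §4]; see [5] for complex groups. Property (P5) comes from the quasi-Poisson bivector [1], taken in case (a) on $G^{2\ell+n}$. For (c), Kaledin [13] proved that there are finitely many leaves and that each $\widehat L$ has symplectic singularities; the remaining properties are elementary.

Besides the étale slice theorem and the Hilbert–Mumford criterion [18], [23], we use four general theorems.

**(T1)** (Kebekus [15, Thm. 5.2]) For morphisms $f\colon T\to X$ of varieties with canonical singularities there is a linear pull-back from forms on $X_{\rm reg}$ to forms on $T_{\rm reg}$. It is functorial in $f$, and it is the usual pull-back on $T_{\rm reg}\cap f^{-1}(X_{\rm reg})$.

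**(T2)** (Luna [18], [23, §6]) Let $V$ be a $G$-module, and $V_H$ the set of points with closed orbit and stabilizer $H$. Then $V_H$ is open in $V^H$ and is a principal $N_G(H)/H$-bundle over its image in $V/\!/G$, which is locally closed. Only finitely many conjugacy classes of $H$ occur.

**(T3)** (Boutot [6]) A reductive quotient of an affine variety with rational singularities has rational singularities. In particular it is Cohen–Macaulay.

**(T4)** (Seidenberg [25]) A derivation of a finitely generated $\mathbb C$-algebra preserves the minimal primes. If the algebra is reduced, the derivation preserves the singular locus and extends to the normalization.

By (P1) and (T1), $f^*\omega_L$ is a regular form for every morphism $f$ from a smooth variety $T$ to $\widehat L$. The identity (P4) holds on a dense open subset of $G\times\widehat L$, hence on its smooth locus. If $r\circ f=e$, functoriality now gives
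$$(g\cdot f)^*\omega_L=f^*\omega_L\qquad\text{for every morphism } g\colon T\to G. \tag{1.1}$$

## 2. Stratified symplectic structures

This section is the algebraic version of a standard argument; compare [27] and [20]. Let $Z_{L,H}$ be the set of points of $Z\cap L$ which have stabilizer $H$ and whose orbit is closed in $X$. A *stratum* of $Y$ is a connected component of one of the sets $q(Z_{L,H})$.

**Theorem 2.1.** *The strata form a finite partition of $Y$. A stratum $S\subseteq q(Z_{L,H})$ is locally closed and smooth, and $\omega_L$ descends to a symplectic form $\omega_S$ on it. For $z\in Z_{L,H}$ over $S$,*
$$T_{q(z)}S=(\ker d_zr/\mathfrak gz)^H. \tag{2.1}$$
*The $v_f$ induce derivations of $\mathcal O(Y)$, and every closed subset of $Y$ stable under them is a union of strata. In particular, $\overline S\setminus S$ is a union of strata and has codimension at least two in $\overline S$.*

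*Proof.* Embed $X$ as a closed subvariety of a $G$-module $V$. By (T2), the strata form a finite partition into locally closed sets, and $Z_{L,H}$ is a principal $N_G(H)/H$-bundle over its image.

The set $L\cap V_H$ is open in the smooth variety $L^H$. By (P2), the restriction of $r$ to it has constant rank $\dim(\mathfrak h^\perp)^H$. Hence $Z_{L,H}$ is smooth, with tangent space $(\ker d_zr)^H$. The $N_G(H)$-orbit has tangent space $(\mathfrak gz)^H$. So $S$ is smooth and (2.1) holds.

By (P3), the restriction of $\omega_L$ to $Z_{L,H}$ is closed and basic. The induced form on $\ker d_zr/\mathfrak gz$ is nondegenerate. It remains so on the invariants, since $H$ is reductive.

The derivation $v_f$ is invariant and annihilates $r$, so it acts on $\mathcal O(Y)$. It is tangent to $Z_{L,H}$, and it induces on $S$ the Hamiltonian vector field of $f$. These fields span the tangent spaces of $S$. Therefore a stable closed set which meets $S$ contains $S$. Finally, $\overline S$ is stable, and all strata have even dimension. $\square$

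## 3. The extension of the reduced form

**Theorem 3.1.** *Let $X$ be as in* (a), (b) *or* (c). *For every stratum $S$, the normalization of $\overline S$ has symplectic singularities, with a form extending $\omega_S$. In particular, the normalization of $Y$ has symplectic singularities.*

The proof uses the following elementary fact.

**Lemma 3.2.** *Let $h\colon T\to S'$ be a surjective morphism of smooth irreducible varieties, and $\alpha$ a rational form on $S'$. If $h^*\alpha$ is regular, so is $\alpha$.*

*Proof.* Let $E\subset S'$ be a prime divisor. Some component of the divisor $h^{-1}(E)$ dominates $E$. Near a general point of this component there are analytic coordinates in which $E=\{y_1=0\}$ and $h$ is given by $y_1=t_1^k$ and $y_i=t_i$ for $2\le i\le\dim S'$.

Write $\alpha=\sum a_I\,dy_I$. The coefficient of $dt_I$ in $h^*\alpha$ is $h^*a_I$ or $kt_1^{k-1}h^*a_I$. If $a_I$ has a pole along $E$, then $h^*a_I$ has a pole of order at least $k$, so this coefficient is not regular. $\square$

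*Proof of Theorem 3.1.* Let $S\subseteq q(Z_{L,H})$, and let $S'\to\overline S$ be a resolution which is an isomorphism over $S$. Let $E\subseteq L$ be the union of the closed orbits over $S$. It is the image of $G\times(Z_{L,H}\cap q^{-1}S)$. By (P4), the forms $\omega_L$ and $q^*\omega_S$ have the same pull-back to this product. Hence they agree on a dense smooth open subset of $E$.

Regard $E$ as a subset of $Z_{\rm red}\times_YS'$. Taking invariants commutes with base change, so the projection of this fibre product to $S'$ is a good quotient. It therefore takes closed $G$-stable sets to closed sets. The irreducible components of the closure of $E$ are $G$-stable, so one of them, say $P$, maps *onto* $S'$.

Let $T\to P$ be a resolution and $h\colon T\to S'$ the resulting surjection. The generic point of $P$ lies in $L$, so the map $T\to\overline L$ lifts to $f\colon T\to\widehat L$. On a dense open subset of $T$ we have $h^*\omega_S=f^*\omega_L$, and the right-hand side is regular on all of $T$. By Lemma 3.2, $\omega_S$ is regular on $S'$.

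By Theorem 2.1, the complement of $S$ in the normalization of $\overline S$ has codimension at least two. So $\omega_S$ extends to the smooth locus of the normalization. The extension is nondegenerate, because its top power vanishes on no divisor. Since $S'$ is a resolution of the normalization, the first assertion follows. The second follows because each irreducible component of $Y$ is the closure of a stratum. $\square$

**Corollary 3.3.** *The variety $\widehat Y=(\widehat Z/\!/G)_{\rm red}$ is regular in codimension one, and its normalization has symplectic singularities.*

*Proof.* Take $X=\overline X$. The natural map $p\colon\widehat Y\to Y$ is finite and surjective. By (T4), the $v_f$ lift to $\widehat X$. They then act on $\widehat Y$, preserving its singular locus and each component $Y_1$.

By Theorem 2.1, $p(Y_1)$ is the closure of a stratum $S$, and the image of $Y_1\cap\operatorname{Sing}\widehat Y$ is a union of strata of smaller dimension. Thus $Y_1\cap p^{-1}S$ lies in the smooth locus of $\widehat Y$, and its complement in $Y_1$ has codimension at least two.

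The map $p$ is étale on this set, because the lifted vector fields project onto the tangent spaces of $S$. So $p^*\omega_S$ is symplectic there. It is regular on any resolution of $Y_1$ which maps to $S'$. $\square$

## 4. The fibres of the quotient map

**Proposition 4.1.** *Let $D\subseteq Z$ be an irreducible closed subset whose generic point lies in the leaf $L$. Then*
$$2\dim D\le\dim L+\dim q(D).$$

*Proof.* Replace $D$ by the closure of $D\cap L$ in $\widehat L$, and $q$ by the quotient map of $\widehat L$. The maps involved are finite, so no dimension changes. By (T2), the union of the closed orbits is constructible. So we can choose a smooth irreducible variety $V'\subseteq r^{-1}(e)$ of dimension $\dim q(D)$ which consists of points with closed orbit and dominates the closure of $q(D)$.

Fix a maximal torus of $G$. By the Hilbert–Mumford criterion, for general $z\in D$ there are $v\in V'$, elements $g,g'\in G$ and a cocharacter $\nu$ of this torus with
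$$\lim_{t\to0}\nu(t)gz=g'v .$$
For fixed $\nu$ this is a closed condition on $(z,v,g,g')$, and there are countably many $\nu$. Hence, for some $\nu$, a smooth irreducible variety $T$ of such quadruples dominates $D$.

Regard $z,v,g,g'$ as morphisms on $T$. Then $\nu(t)gz$ extends to a morphism $\mathbb A^1\times T\to\widehat L$. By (1.1), the pull-back of $\omega_L$ under it equals the pull-back of $z^*\omega_L$ from $T$ where $t\ne0$, and hence everywhere. Restricting to $t=0$ and using (1.1) again, we obtain
$$z^*\omega_L=(g'v)^*\omega_L=v^*\omega_L .$$
The last form is pulled back from $V'$.

Thus, at a general point $z$ of $D$, the restriction of $\omega_L$ to $T_zD$ has rank at most $\dim q(D)$. By (P3), its radical has dimension at most $\dim L-\dim D$. Adding the two bounds gives the assertion. $\square$

Since $\widehat X\to\overline X$ is finite, the proposition also applies to $D\subseteq\widehat Z$, with $L$ the leaf containing the image of the generic point.

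## 5. Torus actions

In this section and the next, $G$ is almost simple and $\ell\ge1$. We write
$$\widehat X=G\times G\times M,\qquad M=G^{2\ell-2}\times\prod\widehat C_j,\qquad d=\dim M,$$
and we assume $d>0$. Then $d$ is even, and $G$ acts on $M$ with finite kernel.

The group $G^{2\ell-2}\times G^n$ acts on $M$, by left translation on the group factors and by conjugation on the others, with finitely many orbits. Let $M_m$ be the orbit of $m$. For a torus $A\subseteq G$ fixing $m$, put
$$\delta(m,A)=\dim(T_mM_m)^A,\qquad\mathcal N(m,A)=\{p\in M: m\in\overline{Ap}\}.$$

We use Lusztig's inequality [19, Prop. 1.2(a)]. Let $JU$ be a Levi decomposition of a parabolic subgroup of a connected reductive group $J'$, let $C$ be a class of $J'$, and let $c\in J$ have $J$-class $C_J$. Then $2\dim(C\cap cU)\le\dim C-\dim C_J$ whenever the intersection is nonempty.

**Lemma 5.1.** *Let $A'\subseteq A$ be tori in $G$, and $m\in M^A$.*

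(i) $2\dim(\mathcal N(m,A)\cap M^{A'})\le\dim M^{A'}-\delta(m,A)$.

(ii) $\dim M/\!/A=d-\dim A$, *and* $\delta(m,A)\le\dim M^A\le d-2\dim A$.

(iii) *If $\delta(m,A)=d-2\dim A$, then $\mathcal N(m,A)$ consists of finitely many $A$-orbits.*

*Proof.* (i) Let $J\subseteq J'$ be the centralizers of $A$ and $A'$. The set $\mathcal N(m,A)$ is a finite union of sets $\{p:\lim_{t\to0}\nu(t)p=m\}$, for cocharacters $\nu$ of $A$. After perturbing $\nu$, we may assume that its centralizer is $J$.

Let $JU$ be the parabolic subgroup of $J'$ defined by $\nu$, and let $g_i$ and $c_j$ be the images in $G$ of the coordinates of $m$. The $A'$-fixed part of the above set maps with finite fibres to
$$\prod g_iU\times\prod(\overline C_j\cap c_jU).$$
We have $2\dim U=\dim J'-\dim J$. Each $\overline C_j\cap J'$ is a finite union of $J'$-classes, to which Lusztig's inequality applies. Now sum over the factors, using
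$$\dim M^{A'}=(2\ell-2)\dim J'+\sum\dim(\overline C_j\cap J'),\qquad\delta(m,A)=(2\ell-2)\dim J+\sum\dim(J\cdot c_j).$$

(ii) The weights of a maximal torus of $G$ on the domain $\mathcal O(M)$ form a monoid of full rank, stable under the Weyl group. This monoid is a group, since every Weyl orbit sums to zero. So the weights of $A$ also form a group of full rank. Hence every $A$-invariant rational function is a quotient of invariant regular functions, and $\dim M/\!/A=d-\dim A$.

The set $\mathcal N(m,A)$ is a fibre of $M\to M/\!/A$, so its dimension is at least $\dim A$. By (i) with $A'$ trivial, $\delta(m,A)\le d-2\dim A$. Finally, $\dim M^A$ is the maximum of $\delta(m,A)$ over $m\in M^A$.

(iii) By (i), and by (ii) applied to $A'$, we have $\dim(\mathcal N(m,A)\cap M^{A'})\le\dim A/A'$. So only finitely many orbits have a stabilizer with identity component $A'$. Only finitely many such $A'$ occur. $\square$

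## 6. The local structure

Let $z=(a,b,m)\in\widehat Z$ have closed orbit. Let $H$ be the identity component of $G_z$, with connected centre $A$ and maximal torus $T_H$. Let $\Omega$ be the orbit of $z$ under $\Gamma=G^{2\ell}\times G^n$, acting as in Section 5. It is a finite étale cover of a leaf of $\overline X$. Put
$$K=\ker(d_zr|T_z\Omega)/\mathfrak gz .$$
As $H$-modules, $T_z\Omega\cong\mathfrak g\oplus\mathfrak g\oplus T_mM_m$, and both $\mathfrak gz$ and $\mathfrak h^\perp$ are isomorphic to $\mathfrak g/\mathfrak h$. Hence (P2) gives
$$K\cong\mathfrak h\oplus\mathfrak h\oplus T_mM_m. \tag{6.1}$$

**Proposition 6.1.** *If $z$ lies over the stratum $S$ of $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$, then*
$$\dim S\le d-2\operatorname{rank}[H,H].$$
*If equality holds, $\mathcal N(m,T_H)$ consists of finitely many $T_H$-orbits.*

*Proof.* The image of $z$ in $\overline X$ has closed orbit, and its stabilizer has identity component $H$. By (2.1), (6.1) and Lemma 5.1(ii),
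$$\dim S\le\dim K^H\le2\dim A+\delta(m,T_H)\le d-2(\dim T_H-\dim A).$$
In the case of equality, Lemma 5.1(iii) applies. $\square$

Call an equivariant map *strongly étale* if it is the base change of an étale map of the quotients. Call two pointed affine $H$-varieties, with fixed base points, *equivalent* if a third one has strongly étale pointed maps to both. By Luna's fundamental lemma, it suffices to have equivariant maps which are étale at the base point.

**Lemma 6.2.** *There are an affine $G_z$-variety $W\ni z$ with rational singularities and an equivariant map $\mu\colon W\to\mathfrak h^*$ with the following properties.*

(i) *There is a strongly étale map $G\times^{G_z}\mu^{-1}(0)\to\widehat Z$ sending $[e,z]$ to $z$.*

(ii) *As an $H$-variety, $(W,z)$ is equivalent to $(\mathfrak h\times\mathfrak h\times M,(0,0,m))$.*

*Proof.* All choices are $G_z$-equivariant; they exist because $G_z$ is reductive. Take a Luna slice at $z$, cut out by a map $\varphi_1\colon\widehat X\to\mathfrak gz$ whose differential at $z$ is the identity on $\mathfrak gz$. Split $\mathfrak g=\mathfrak h^\perp\oplus\mathfrak h^*$, and choose $(\psi_1,\psi_2)\colon G\to\mathfrak h^\perp\oplus\mathfrak h^*$ vanishing at $e$, with differential the identity there. Put
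$$W=\{\varphi_1=0,\ \psi_1\circ r=0\},\qquad\mu=\psi_2\circ r .$$
After shrinking $W$ to a saturated affine neighbourhood of $z$, assertion (i) is the slice theorem, restricted to $\widehat Z$.

For (ii), let $Q$ be the zero scheme of a map $\widehat X\to T_z\Omega$ vanishing at $z$, whose differential along $\Omega$ is the identity. Let $\Gamma_1\subseteq\Gamma$ be a smooth subvariety through $1$, stable under conjugation by $G_z$, whose tangent space is complementary to that of the stabilizer $\Gamma_z$. By the Jacobian criterion, the action map $\Gamma_1\times Q\to\widehat X$ is étale at $(1,z)$. In particular, $Q$ has rational singularities at $z$.

Now let $\varphi\colon\widehat X\to E$ be an equivariant map to a module, with $\varphi(z)=0$, which is submersive along $\Omega$ at $z$. Let $K_\varphi\subseteq T_z\Omega$ be the kernel of its differential. Choose a map $\Gamma_1\to K_\varphi$ vanishing at $1$, whose differential is a projection onto $K_\varphi$. Together with $\varphi$ it gives a map $\Gamma_1\times Q\to E\times K_\varphi\times Q$ over $Q$, which is étale at $(1,z)$ by the same criterion. Hence $\varphi^{-1}(0)$ is equivalent to $K_\varphi\times Q$.

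Apply this first to $\varphi=(\varphi_1,\psi_1\circ r)$, which is submersive by (P2). We find that $W$ is equivalent to $K\times Q$, so it has rational singularities after shrinking. Apply it next to étale coordinates at $(a,b)$ on the first two factors of $\widehat X$. We find that $M$ is equivalent to $T_mM_m\times Q$. Now (ii) follows from (6.1). $\square$

## 7. Surfaces of positive genus

**Theorem 7.1.** *Let $G$ be a connected reductive group, let $\ell\ge1$, and let the classes $C_j$ be arbitrary. The scheme $\operatorname{Rep}(\pi,G)_{\widehat{\mathbf C}}$ is reduced and normal, and it has symplectic singularities. In particular, if the $\overline C_j$ are normal, then $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$ has symplectic singularities.*

We first treat the situation of Sections 5 and 6.

**Proposition 7.2.** *Let $G$ be almost simple and $d>0$. Then $\widehat Z$ is reduced and Cohen–Macaulay, of pure dimension $d+\dim G$.*

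*Proof.* Let $D$ be an irreducible component of $\widehat Z$. Locally, $\widehat Z$ is defined by $\dim G$ equations in the Cohen–Macaulay variety $\widehat X$ of dimension $d+2\dim G$. So $\dim D\ge d+\dim G$.

By Proposition 6.1, $\dim q(D)\le d$. Proposition 4.1 now forces $\dim D=d+\dim G$ and $\dim q(D)=d$, and it forces $D$ to meet the open leaf. In particular, $\widehat Z$ is Cohen–Macaulay.

Choose $z\in D$ with closed orbit, lying over a stratum of dimension $d$. By Proposition 6.1, $H$ is a torus and $\mathcal N(m,H)$ has finitely many orbits. By Lemma 6.2, the fibre $q^{-1}(q(z))$ has finitely many $G$-orbits. Its intersection with $D$ has dimension at least $\dim D-d=\dim G$, so it contains a point with finite stabilizer.

A general point of $D$ therefore has finite stabilizer and lies in the open leaf. By (P2), $r$ is a submersion there. So $\widehat Z$ is generically reduced and, being Cohen–Macaulay, reduced. $\square$

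**Key Lemma 7.3.** *Let $G$ be almost simple and $d>0$. Then $\widehat Z/\!/G$ is Cohen–Macaulay at every point lying over a stratum of dimension at least $d-2$.*

Before proving this, we deduce the theorem.

*Proof of Theorem 7.1.* By Corollary 3.3, it suffices to show that the scheme $\widehat Z/\!/G$ is normal.

**Step 1: $G$ is almost simple and $d>0$.** By Proposition 7.2, $\widehat Z/\!/G$ is reduced, so it equals $\widehat Y$. Let $B\subseteq\widehat Y$ be the preimage of the union of the strata of dimension at most $d-4$. It is closed by Theorem 2.1.

The open set $\widehat Y\setminus B$ is Cohen–Macaulay by the Key Lemma, and regular in codimension one by Corollary 3.3. Hence it is normal. By Proposition 4.1,
$$\dim q^{-1}(B)\le\tfrac12\big((d+2\dim G)+(d-4)\big)=\dim\widehat Z-2 .$$
Since $\widehat Z$ is Cohen–Macaulay, $\mathcal O(\widehat Z)=\mathcal O(\widehat Z\setminus q^{-1}B)$. Taking invariants gives $\mathcal O(\widehat Y)=\mathcal O(\widehat Y\setminus B)$, which is a finite product of normal domains.

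**Step 2: $G$ is almost simple and $d=0$.** Then $\ell=1$, all the classes are central, and $\widehat Z$ is defined by $[a,b]=\zeta$ for a central element $\zeta$. This is the known case of the closed torus.

Indeed, $\langle\zeta\rangle^2$ acts trivially on $\widehat Z/\!/G$, because $(a,\zeta b)$ and $(\zeta^{-1}a,b)$ are the conjugates of $(a,b)$ by $a$ and by $b$. Hence $\widehat Z/\!/G$ is open and closed in the scheme $\operatorname{Hom}(\mathbb Z^2,G')/\!/G'$, where $G'=G/\langle\zeta\rangle$. This scheme is reduced and normal by [26, Thm. A], which rests on [17]. We use these results nowhere else.

**Step 3: $G$ is arbitrary.** Choose a central isogeny $\widetilde G\to G$ with kernel $\Delta$, where $\widetilde G$ is a product of a torus and almost simple groups. Lift each $C_j$ to a class $\widetilde C_j$ of $\widetilde G$, and let $\Delta_j\subseteq\Delta$ be its stabilizer under translation. Let $\widetilde X$ and $\widetilde r$ be the analogues of $\widehat X$ and $r$ for these data.

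Then $\widehat X=\widetilde X/\Delta'$, where $\Delta'=\Delta^{2\ell}\times\prod\Delta_j$. The isogeny is étale, so the scheme theoretic preimage of $\widehat Z$ is the disjoint union of the fibres $\widetilde r^{-1}(\zeta)$ for $\zeta\in\Delta$. Thus $\widehat Z/\!/G$ is a finite quotient of the disjoint union of the schemes $\widetilde r^{-1}(\zeta)/\!/\widetilde G$.

Each of these schemes is a product over the factors of $\widetilde G$. The torus contributes a torus or the empty set. An almost simple factor contributes a space treated in Step 1 or Step 2, with one additional central class. Products and finite quotients preserve normality. $\square$

*Proof of the Key Lemma.* Represent the point by $z$ as in Section 6, and put $k=\dim H$. By Proposition 6.1, either $H$ is a torus, or $[H,H]$ has rank one and $\mathcal N(m,T_H)$ has finitely many orbits.

The quotient $\widehat Z/\!/G$ has dimension at most $d$. Its local ring is, up to an étale extension, that of $\mu^{-1}(0)/\!/G_z$, and passing to invariants under $G_z/H$ does not lower depth. So it suffices to show that $\mathcal O(\mu^{-1}(0))^H$ has depth at least $d$ at the image of $z$. All depths below are taken at the corresponding maximal ideal $\mathfrak p$ of $\mathcal O(W)^H$.

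The variety $W$ is Cohen–Macaulay of dimension $d+2k$. By Proposition 7.2, $\mu^{-1}(0)$ has dimension $d+k$. Hence the Koszul complex of $\mu$ is exact. Taking invariants gives an exact sequence
$$0\to F_k\to\dots\to F_0\to\mathcal O(\mu^{-1}(0))^H\to0,\qquad F_i=(\Lambda^i\mathfrak h\otimes\mathcal O(W))^H .$$
It suffices to prove that
$$\operatorname{depth}F_i\ge d+i\qquad(0\le i\le k). \tag{7.1}$$

By (T3), $W/\!/A$ and $W/\!/H$ are Cohen–Macaulay. By Lemma 6.2(ii), their dimensions, and the fibre of $W/\!/A\to W/\!/H$ through the base point, can be computed on $\mathfrak h\times\mathfrak h\times M$. Lemma 5.1(ii) gives
$$\dim W/\!/A=d+2k-\dim A .$$
If $H$ is a torus, each $F_i$ is free over $\mathcal O(W)^H$, which has dimension $d+k$. This proves (7.1) in that case.

Now let $H'=[H,H]$ have rank one, so that $k=\dim A+3$ and $\dim W/\!/A=d+k+3$. General $H'$-orbits in $\mathfrak h\times\mathfrak h$ are closed and three dimensional. The same is then true in $\mathfrak h\times\mathfrak h\times(M/\!/A)$, so $\dim W/\!/H=d+k$. Since $H$ acts trivially on $\Lambda^k\mathfrak h$, we have $F_k\cong\mathcal O(W)^H$. This proves (7.1) for $i=k$.

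Next we bound the fibre of $W/\!/A\to W/\!/H$. By the Hilbert–Mumford criterion, it is
$$H'\cdot(\mathfrak n\times\mathfrak n\times N_0),$$
where $\mathfrak n\subset\mathfrak h$ is the positive root line and $N_0\subseteq M/\!/A$ is the set attracted to the image of $m$ by the positive coroot. The set $N_0$ lies in the image of $\mathcal N(m,T_H)$. This image consists of finitely many orbits of the one dimensional torus $T_H/A$, so $\dim N_0\le1$. The set $\mathfrak n\times\mathfrak n\times N_0$ is stable under a Borel subgroup of $H'$. Hence the fibre has dimension at most $1+2+1=4$.

The fibre therefore has codimension at least $d+k-1$ in the Cohen–Macaulay variety $W/\!/A$. It follows that
$$H^j_{\mathfrak p}(\mathcal O(W)^A)=0\qquad\text{for } j<d+k-1 .$$
Since $A$ acts trivially on $\mathfrak h$, each $F_i$ is a direct summand of $\Lambda^i\mathfrak h\otimes\mathcal O(W)^A$ as an $\mathcal O(W)^H$-module. Thus $\operatorname{depth}F_i\ge d+k-1$, which proves (7.1) for $i<k$. $\square$

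We note a consequence of Proposition 7.2. For $\mathrm{SL}_N$, the flatness assertion is due to Larsen and Lu [16].

**Corollary 7.4.** *For an almost simple group $G$, the commutator map $G\times G\to G$ is flat, with reduced fibres, over the complement of the centre.*

*Proof.* Take $\ell=n=1$, and let $C_1$ be the class of $w^{-1}$, for a noncentral $w$. The open part of $\widehat Z$ lying over $C_1$ is a homogeneous bundle whose fibre is the fibre of the commutator map over $w$. So this fibre is reduced of pure dimension $\dim G$. Source and target are smooth, and flatness follows. $\square$

## 8. A sphere with four punctures

**Theorem 8.1.** *Let $G=\mathrm{Sp}_4$, $\ell=0$ and $n=4$, and let each $C_j$ be the semisimple class with eigenvalues $\sqrt{-1},-\sqrt{-1},1,1$. Then $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$ is not normal.*

*Proof.* Write $\mathbb C^4=V_0\oplus V_1$ as an orthogonal sum of symplectic planes. Let $\mathbf i,\mathbf j$ generate a quaternion subgroup of $\mathrm{Sp}(V_0)$, acting trivially on $V_1$. The point $z=(\mathbf i,\mathbf i^{-1},\mathbf j,\mathbf j^{-1})$ lies in $\overline Z$. Its orbit is closed, since the representation has finite image. Its stabilizer is the product of $H=\mathrm{Sp}(V_1)$ and the centre of $G$.

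As $H$-modules, the tangent space of each class is $\mathbb C^2\oplus V_1^{\oplus2}$, and $\mathfrak g/\mathfrak h\cong\mathbb C^3\oplus V_1^{\oplus2}$. Hence
$$K=\ker d_zr/\mathfrak gz\cong\mathbb C^2\oplus(V_1\otimes E),\qquad\dim E=4 .$$
The symplectic form on $K$ induces a nondegenerate symmetric form on $E$.

Near $z$, the extended moduli space construction [8, Thm. 7.1], [2, §3] turns the smooth variety $\overline X$ into a holomorphic Hamiltonian $G$-space with moment map $\log\circ\, r$. Its form agrees at $z$ with the quasi-Hamiltonian one. The slice construction in Lemma 6.2(i) works in any genus, and we carry it out formally at $z$, with $(\psi_1,\psi_2)=\log$. Then $W$ is a formal symplectic manifold with tangent space $K$, and $\mu$ is a moment map for $H$.

By the equivariant Darboux theorem, $(W,\mu)$ is isomorphic to the formal neighbourhood of $0$ in $K$ with its quadratic moment map. So $\overline Z/\!/G$ is formally isomorphic at $q(z)$ to the linear symplectic reduction of $K$ by $H$, at its vertex.

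This linear reduction is known to be reducible [29, §4]; here is the computation. Write a point of $V_1\otimes E$ as a pair $(u,v)\in E^2$. The moment map has components $u\cdot u$, $u\cdot v$ and $v\cdot v$, and the invariants are generated by the coordinates of $u\wedge v$. With its reduced structure, the reduction is therefore the product of $\mathbb C^2$ with the cone over the isotropic planes in $E$.

The two families of isotropic planes give two distinct components through the vertex. Hence the completed local ring of $\operatorname{Rep}(\pi,G)_{\overline{\mathbf C}}$ at $q(z)$ has two minimal primes, and the variety is not normal there. $\square$
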